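\documentclass[11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{exmp}{Example}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\Kum}{\mathrm{Kum}}
\newcommand{\Pic}{\mathrm{Pic}}

\begin{document}

\title{A characterization of Hyperkähler manifolds of generalized Kummer type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a projective Hyperkähler manifold of dimension at least $12$, with $b_2\geq 7$, Picard number two and a Lagrangian fibration. We prove that if an ample line bundle induces on the fibers a polarization whose kernel is nonzero and fixed by monodromy, then $X$ is a deformation of a generalized Kummer variety. Nothing is assumed about the singular fibers.
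\end{abstract}

\maketitle

\section{Introduction}

By a \emph{Hyperkähler} (HK) manifold we mean a simply connected compact Kähler manifold whose holomorphic $2$-forms are the multiples of one symplectic form. The known deformation types are Beauville's series $K3^{[n]}$ and $\Kum_n$, of dimension $2n$, and O'Grady's examples OG6 and OG10. It is not known whether this list is complete.

The SYZ conjecture is now a theorem \cite{EM,OA}, and the base of a Lagrangian fibration is a projective space \cite{OA,Liu}. Thus every HK manifold with $b_2\geq5$ deforms to a projective one of Picard number two which is fibered in abelian varieties over $\P^n$. The classification problem becomes that of recognizing the deformation type from such a fibration.

The first invariant of a fibration is the kernel of the polarization of its fibers. For the known types, monodromy acts trivially on the kernel of the primitive polarization \cite{KimDual}. When a line bundle induces a principal polarization, the Riemann--Roch polynomial is that of $K3^{[n]}$ \cite{RO,DHMV}, and Debarre, Huybrechts, Macrì and Voisin deduce the deformation type in dimension four. Our main result (Theorem \ref{thm:main}) treats the other case: if the kernel is constant and nonzero, $n\geq 6$ and $b_2\geq 7$, then the manifold is of $\Kum_n$-type.

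The proof has a numerical and a geometric part. The direct image of the polarization is a sum of copies of one line bundle. This determines the Riemann--Roch polynomial, hence the number of singular fibers over a line, and produces a unimodular lattice of rank $2n+6$. A root system in this lattice leads to a surface whose hyperplane sections generate the fibers, and we show that the surface is abelian.

The closest earlier work is that of Fu, Wang and Zheng \cite{FWZ}, who prove for $n\geq10$ that $b_2\leq23$, with equality only for $K3^{[n]}$-type. We use their evaluation maps, and the passage from a root system to a curve and then to a surface follows their plan, as does the rank bound in Proposition \ref{prop:curve}. In their situation $b_2\geq23$ and the surface is a K3. Here we must deal with small $b_2$, with irregular surfaces, and with the exceptional root systems, which are the reason for their bound $n\geq10$. The reconstruction of a surface from a fibration goes back to Sawon \cite{SawJac}, and the use of the Radon transform for it is also proposed in \cite{Report}.

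Finally, some bound on the dimension is needed, because of OG6. We do not treat $n=4,5$ or $b_2\leq 6$.

\section{Preliminaries}

Let $X$ be a HK manifold of dimension $2n$ with Beauville--Bogomolov form $q_X$. The Riemann--Roch polynomial is defined by $\chi(X,M)=RR_X(q_X(M))$. It satisfies $RR_X(0)=n+1$ and $RR_X(q_X(\alpha))\in\Z$ for every $\alpha\in H^2(X,\Z)$ \cite[\S2.2]{DHMV}, and its coefficients are positive \cite{Jiang}. We also need the following bound.

\begin{thm}[\cite{BS}]\label{thm:BS}
If $RR_X(2y)=(n+1)\binom{y+n}{n}$ and $n\geq 2$, then $b_2(X)\leq n+5$.
\end{thm}

Let $\pi:X\to B=\P^n$ be a Lagrangian fibration and put $F=\pi^*\O(1)$. Denote by $\Delta$ the discriminant hypersurface and by $U$ its complement. An ample line bundle $L$ defines an alternating form $\theta$ on $\Lambda=H_1(X_b,\Z)$, for $b\in U$. Let $\Lambda^\vee\subset\Lambda_\Q$ be the dual lattice.

\begin{defn}
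The \emph{polarization kernel} is $K(L)=\Lambda^\vee/\Lambda$. Its order is $r^2$, where $r=h^0(X_b,L)$ is the Pfaffian of $\theta$. It is \emph{constant} if $\pi_1(U)$ acts trivially on it.
\end{defn}

\begin{exmp}[\cite{Yos}, {\cite[\S3.3]{DHMV}}]\label{ex:kum}
Let $(S,D)$ be a very general abelian surface of type $(1,n+1)$. The Albanese fiber of the moduli space of sheaves with Mukai vector $(0,D,0)$ is of $\Kum_n$-type and has Picard number two. It is fibered over $|D|$ in translates of the kernels of $\mathrm{Jac}(C)\to S$. It carries an ample $L$ with $r=n+1$, and $K(L)=\ker(\Pic^0(S)\to S)$ is constant.
\end{exmp}

\begin{thm}\label{thm:main}
Let $X$ be a projective HK manifold of dimension $2n\geq12$, with $b_2(X)\geq7$ and Picard number two. Let $\pi:X\to\P^n$ be a Lagrangian fibration and $L$ an ample line bundle. If $K(L)$ is constant and nonzero, then $X$ is of $\Kum_n$-type.
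\end{thm}

By Example \ref{ex:kum}, this characterizes the deformation type. The proof is completed in Proposition \ref{prop:final}, and we keep the hypotheses from now on.

The group $K(L)$ acts on $X$ birationally, by translations. It fixes $F$ and the symplectic form $\sigma$. As it is finite and the Picard number is two, it acts trivially on $H^2(X,\Z)$. So the action is biregular and extends to all small deformations. On a small deformation of $(X,F,L)$ the fibration persists \cite{MatDef}, and the group still acts by translations preserving $L$. We may therefore assume that $(X,F,L)$ is very general. Then the rational transcendental Hodge structure $T$, of dimension $t=b_2-2\geq5$, has Hodge group $\mathrm{SO}(T)$.

Let $V=R^1\pi_*\Q|_U$, and let $A\to U$ be the abelian scheme of translations. As a quotient of $T^*U$, it has a symplectic form. We write $j$ for open embeddings and omit Tate twists.

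\begin{thm}[{\cite[\S\S2--3]{FWZ}}]\label{thm:FWZ}
For very general $X$ with $n\geq6$ and $b_2\geq7$ the following hold.
\begin{enumerate}
\item The monodromy of $V$ is Zariski dense in $\mathrm{Sp}_{2n}$. For very general $x$, the Mumford--Tate group of $A_x$ is $\mathrm{GSp}_{2n}$.
\item We have $IH^1(B,V)=T$. For a line $\ell$ transverse to $\Delta$ there is an orthogonal decomposition $H^1(\ell,j_*V)=T\oplus W$, with $W$ of type $(1,1)$. As $\ell$ varies, monodromy fixes $T$ and acts on $W$ through a finite group $G$, irreducibly if $W\neq0$.
\item Let $\mathcal Y$ be the $G$-cover of the Grassmannian of lines which trivializes $W$. Every $s$ in a suitable lattice of $W$ gives a section of $A$ over each general line parametrized by $\mathcal Y$, additively and equivariantly in $s$. The pullback of the symplectic form of $A$ to the universal line comes from $\mathcal Y$.
\item For very general $x$, the part $Y$ of $\mathcal Y$ lying over the $\P^{n-1}$ of lines through $x$ is integral. Evaluation gives morphisms $e_s:Y\to A_x$, nonconstant for $s\neq0$. They identify $Y/\mathrm{Stab}(s)$ with the normalized projective conormal variety of $e_s(Y)$.
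\item Write $a_s=e_s^*a$ for $a\in V_x$, and let $h$ be the hyperplane class of $\P^{n-1}$. Let $R^3$ be the image of $H^3(Y,\Q)$ in the cohomology of a resolution. As $x$ varies, $\mathrm{Hom}_G(W,R^3)$ is a subquotient of the sum of $V$ and a constant local system. Every morphism from $V$ to it is a multiple of $a\mapsto(s\mapsto ha_s)$.
\end{enumerate}
\end{thm}

\section{Riemann--Roch polynomial and singular fibers}

We compute $RR_X$ from the direct image of $L$, as Ríos Ortiz \cite{RO} and \cite[Theorem 3.1]{DHMV} do when this sheaf has rank one.

\begin{prop}\label{prop:RR}
We have $r=n+1$, $q_X(L,F)=1$ and $RR_X(2y)=(n+1)\binom{y+n}{n}$. The form $q_X$ is even, and $t\leq n+3$.
\end{prop}

\begin{proof}
The map $\pi$ is flat and $R^i\pi_*L=0$ for $i>0$, so $\pi_*L$ is locally free of rank $r$. The pairs formed by $g\in K(L)$ and an isomorphism $g^*L\cong L$ make up a Heisenberg group, which acts $\O_B$-linearly on $\pi_*L$. Its only irreducible representation of weight one has dimension $r$. Hence $\pi_*L\cong\O(k)^{\oplus r}$ for some $k$. Put $d=q_X(L,F)$. Twisting by powers of $F$ we find
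\[
RR_X(2dy)=r\binom{y+x+n}{n},\qquad x=k-\frac{q_X(L)}{2d}\in\Q.
\]
Positivity of the coefficients gives $x>-1$. The equation $r\binom{x+n}{n}=n+1$, with $r\geq2$, gives $x<1$. Suppose that $x=p/s$ in lowest terms with $s\geq2$. Then $\prod_{i=1}^n(p+is)$ is prime to $s$, so it divides $(n+1)!$. But it is at least $(2n-1)!!>(n+1)!$. Therefore $x=0$ and $r=n+1$.

If $q_X(\alpha)/2d$ has denominator $s$, the integrality of $RR_X(q_X(\alpha))$ gives $s^n\mid n+1$, so $s=1$. Since $q_X$ is primitive, $d=1$ and $q_X$ is even. The bound on $t$ is Theorem \ref{thm:BS}.
\end{proof}

Comparing the two leading coefficients with Hirzebruch--Riemann--Roch, we get
\begin{equation}\label{eq:fujiki}
\begin{aligned}
\alpha^2L^{n-1}F^{n-1}&=r(n-1)!\,q_X(\alpha)\quad\text{for }\alpha\perp F,\\
c_2(X)L^{n-1}F^{n-1}&=r(n-1)!\cdot6(n+1).
\end{aligned}
\end{equation}
Fix a general line $\ell$. Let $\mu_i$ be the monodromies on $\Lambda$ around the points of $\ell\cap\Delta$, and put $\Lambda_i=\Lambda\cap(\mu_i-1)\Lambda_\Q$. With a fixed sign convention, write $\tau_\delta(x)=x+\theta(x,\delta)\delta$.

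\begin{lem}\label{lem:fibers}
Every singular fiber over $\ell$ is of one of two kinds.
\begin{itemize}
\item Type I: $\Lambda_i=\Z\delta$ and $\mu_i=\tau_\delta$.
\item Type II: $\Lambda_i=\Z\delta\oplus\Z\delta'$ is unimodular, and $\mu_i=\tau_\delta\tau_{\delta'}$ has order $6$.
\end{itemize}
Counting those of type II twice, there are $6(n+1)$ of them.
\end{lem}

\begin{proof}
By \cite[Corollary 1.2]{KOS} the fibers are reduced, of type I, II, III or IV in the sense of \cite{HO}. The preimage of each component of $\Delta$ is irreducible, because the Picard number is two. Let $r(n-1)!\,w_i$ be the $L$-degree of the critical scheme in the $i$-th fiber. The critical scheme of $\pi$ represents $c_2(X)$ modulo $F^2$ (cf.\ \cite{SawDisc}), so $\sum w_i=6(n+1)$ by \eqref{eq:fujiki}.

We use the values of $w_i$ given by the local models. They are collected in \cite[\S2.3 and the proof of Lemma 4.6]{FWZ6} for $n=3$, and the computation is the same for all $n$.

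In type I we have $\mu_i(x)=x+w_i\theta(x,\delta)\delta$ with $\delta$ primitive. The normalized components of the fiber are $\P^1$-bundles over the components of the critical locus, and $L$ has the same degree $e$ on all the rulings. Computing $L^n$ on the fiber gives $ew_i=1$. On the other hand $(\mu_i-1)\Lambda^\vee\subset\Lambda$ gives $w_i\in\Z$. Hence $w_i=1$.

In types II, III, IV the lattice $\Lambda_i$ has rank two, and $\mu_i-1$ has determinant $1,2,3$ on it. If $a$ is the degree of $\theta$ on $\Lambda_i$, then $w_i=2/a,\,3/a,\,4/a$ respectively. Computing $L^n$ shows that $L$ has total degree $a$ on the Kodaira curve. Now $\Lambda^\vee$ projects onto $a^{-1}\Lambda_i$, so $(\mu_i-1)\Lambda^\vee\subset\Lambda$ forces $a^2\leq3$. Thus $a=1$, the Kodaira curve is irreducible, the type is II and $w_i=2$.
\end{proof}

\section{The root system}

Let $P$ be $H^1(\ell,j_*\Lambda^\vee)$ modulo torsion. We give it the cup product defined by $\theta$, with the sign which makes it positive definite on $W$.

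\begin{lem}\label{lem:lattice}
The lattice $P$ is unimodular of rank $2n+6$, and $P\cap T$ is even. In particular $m=\dim W=2n+6-t$ satisfies $n+3\leq m\leq 2n+1$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:fibers}, the monodromy on $\ell$ is described by $\kappa=6(n+1)$ transvections $\tau_\delta$, and $(\mu_i-1)\Lambda^\vee=\Lambda_i$. So the parabolic cocycles form the kernel $\mathcal K$ of the boundary map $\Z^\kappa\to\Lambda$ on the lattice of thimbles. The cup product is the restriction of the Seifert form, whose matrix is triangular with ones on the diagonal. The coboundaries lie in $\mathcal K\cap\mathcal K^\perp$ and have the same rank $2n$ as $\mathcal K^\perp$. Hence $P=\mathcal K/\mathcal K^\perp$ is unimodular of rank $\kappa-4n$.

Let $B^\circ\subset B$ be an open set, with complement of codimension at least two, over which the local models apply. The fibers there are reduced, so $R^1\pi_*\Z=j_*\Lambda^\vee$ on $B^\circ$. An integral cocycle whose class is in $T$ vanishes on the kernel of $\pi_1(\ell\cap U)\to\pi_1(U)$, because it does so rationally. It therefore defines a class in $H^1(B^\circ,R^1\pi_*\Z)$.

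The Leray differential of this class in $H^3(B^\circ,\Z)$ vanishes rationally, and that group is torsion-free. So the class lifts to $\alpha\in H^2(\pi^{-1}B^\circ,\Z)=H^2(X,\Z)$, with $\alpha\perp F$. On a smooth fiber we have $\int ab\,L^{n-1}=\pm r(n-1)!\,\theta(a,b)$ for $a,b\in\Lambda^\vee$. By \eqref{eq:fujiki}, the square of our class in $P$ is then $\pm q_X(\alpha)$, which is even.
\end{proof}

\begin{lem}\label{lem:nonlinear}
The discriminant is not a union of hyperplanes.
\end{lem}

\begin{proof}
Suppose that it is. Fix a component $H$ with local equation $z$, and let $H^\circ$ be the complement in $H$ of the other components. Each $\gamma\in\Lambda_\C$ defines a multivalued closed $1$-form $\omega_\gamma(\xi)=\int_\gamma\iota_\xi\sigma$ on $U$.

Near $H^\circ$, the form $\sigma$ identifies $T_B$ with the Hodge subbundle of the Deligne extension of $V$ with residues in $(-1,0]$; see \cite{MatHDI} and \cite[proof of Proposition 2.4]{FWZ}. In type I take $\gamma=\delta$ and $\beta=1$. In type II take $\beta=5/6$ and let $\gamma\in\Lambda_{i,\C}$ be the corresponding eigenvector. Then $z^{1-\beta}\omega_\gamma$ is holomorphic and nowhere zero near $H^\circ$. Since all the period forms are closed,
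\[
\omega_\gamma=d(uz^\beta)\qquad\text{with $u$ invertible near }H^\circ .
\]
Monodromy along $H^\circ$ preserves $\Lambda_i$ and commutes with $\mu_i$. So it multiplies $\gamma$ by an $e$-th root of unity, where $e=2$ in type I and $e=6$ in type II. Thus $u^{-e}$ is a nowhere vanishing section of $\O(e\beta)$ on $H^\circ$.

We claim that $1/u$ is locally bounded on $H$. In type I, the Hamiltonian flow of $uz$ is a nontrivial circle action of period one. At a singular point of $\pi^{-1}(H)$ its linearization has an eigenvalue of modulus at least $2\pi$. This linearization is $u$ times that of the Hamiltonian field of $z$, and the latter is locally bounded because $\pi$ is proper.

In type II we use the Hodge norm on $\Omega_U$, which is seminegatively curved. The function $\log\|dz\|-\frac16\log|z|$ is plurisubharmonic, and is locally bounded above near the smooth points of $\Delta$. So it extends across all of $\Delta$ as a plurisubharmonic function. Along $H^\circ$ the norm $\|\omega_\gamma\|$ tends to a positive constant, so our function tends to $-\log|u|$ plus a constant. This proves the claim.

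Consequently $u^{-e}$ is a product of two or five linear forms on $H$. As $\dim H\geq5$, they have a common zero $b$. In affine coordinates centered at $b$, the function $u|_H$ is homogeneous of degree $-\beta$. Take a general $v\in H$ and a vector $v'$ with $z(v')=1$. Consider the map $(s,y)\mapsto s(v+yv')$ on a small bidisc. Since $\Delta$ consists of hyperplanes, its preimage is $\{sy=0\}$. For $s\neq 0$ the function
\[
f(s,y)=y^{1-\beta}\omega_\gamma(\partial_y)
\]
is holomorphic in $y$, and $|f(s,0)|$ is a nonzero constant.

Near a general value of $y$, and after a base change in $s$, the pulled back family has a semistable model which maps to $X$. The components over $s=0$ map to the Lagrangian fiber $\pi^{-1}(b)$, so $\sigma$ vanishes on them. Hence the relative logarithmic $1$-form $\iota_{\partial_y}\sigma$ is divisible by $s$, and its periods tend to zero with $s$. Thus $f\to0$ uniformly on a general circle $|y|=\mathrm{const}$. This contradicts the maximum principle.
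\end{proof}

Let $\Phi$ be the set of vectors of square $2$ in $P\cap W$. It is a simply laced root system, preserved by $G$.

Let $\ell$ turn around a general tangent line to a nonlinear component of $\Delta$. The resulting \emph{half twist} $g\in G$ exchanges two nearby points with the same monodromy $\mu_i$. The image of $g-1$ is spanned by the cocycles supported at these two points. In type I these are the multiples of $(\delta,-\delta)\in\Phi$, and $g$ is the reflection in this root. In type II they form a lattice $A_2$, on which $g$ acts as $-\mu_i$, so $g$ has order three.

\begin{prop}\label{prop:roots}
The root system $\Phi$ spans $W$, and $G$ permutes its irreducible components transitively. If they have rank at least $n-1$, they are of type $A$ or $D$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:nonlinear} there is a half twist, so $\Phi\neq\emptyset$. The first assertion follows from the irreducibility of $W$.

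Suppose that there are $k$ components of type $E$ and of rank at least $n-1$. Since $9\leq m\leq2n+1$, we have $k=2$ and $t\in\{6,8\}$. The group $G$ fixes $T$ and $P$ is unimodular, so $G$ acts trivially on the discriminant group of $P\cap W$. It also exchanges the two components. Therefore $P\cap W$ is neither $E_6^2$ nor $E_7^2$. All the remaining integral overlattices of $E_6^2$, $E_7^2$ and $E_8^2$ are unimodular. Then $P\cap T$ is even and unimodular, of signature $(t-2,2)$. This requires $t\equiv4\pmod 8$, a contradiction.
\end{proof}

\section{Construction of a surface}

Fix a very general $x\in U$ and put $N=n-1=\dim Y$. We work in the cohomology of a resolution of $Y$. Let $\eta_s$ be the pullback by $e_s$ of the polarization of $A_x$. Thus $\eta_s=\sum_k\alpha^k_s\beta^k_s$ for a symplectic basis $\alpha^k,\beta^k$ of $V_x$, whose form we again call $\theta$. We extend $a_s$ and $\eta_s$ to real $s$. The $\eta_s$ are represented by semipositive forms, and $h$ by a form which is also positive at a general point. So a nonzero product of classes $\eta_s$ stays nonzero when multiplied by powers of $h$, up to total degree $2N$.

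\begin{prop}\label{prop:curve}
For some $s$ the image $e_s(Y)$ is a curve.
\end{prop}

\begin{proof}
A $G$-invariant tensor in $W^{\otimes4}$ defines, by cup product, a morphism $V^{\otimes3}\to\mathrm{Hom}_G(W,R^3)$. By parts (1) and (5) of Theorem \ref{thm:FWZ}, it has the form
\begin{equation}\label{eq:cov}
a\otimes b\otimes c\longmapsto\Big(s\mapsto h\big(\lambda_1\theta(a,b)c_s+\lambda_2\theta(a,c)b_s+\lambda_3\theta(b,c)a_s\big)\Big).
\end{equation}
In particular it vanishes when $a,b,c$ are holomorphic.

Let $W_1$ be the span of a component of $\Phi$, and let $i,i'$ run over an orthonormal basis of $W_1$. Put $\eta=\sum_i\eta_i$. Let $d\geq1$ be the dimension of the image of $Y$ under all the $e_s$, $s\in W_1$, taken together. It is the largest exponent with $\eta^d\neq0$. Apply \eqref{eq:cov} to the sum of the tensor squares of the inner products of the components. For $s\in W_1$ we obtain
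\begin{equation}\label{eq:block}
\eta\,c_s=\lambda h\,c_s,\qquad\text{and}\qquad\Big(\sum_ia_ib_i\Big)c_s=0\ \text{ for holomorphic }a,b,c.
\end{equation}
The first relation gives $\eta^2=\lambda h\eta$. If $d<N$, then $0=\eta^{d+1}=\lambda h\eta^d$. So $\lambda=0$ and $d=1$, and we are done.

Assume $d=N$. The holomorphic $c_s$ span the cotangent space at a general point, so \eqref{eq:block} gives $\sum_ia_ib_i=0$ for holomorphic $a,b$. The primitive part of $\bigwedge^2V_x$ is a simple Hodge structure. Hence $\sum_ia_ib_i=\theta(a,b)\eta/n$ for all $a,b$.

Let $\mathcal M$ be the symmetric matrix with entries $\eta_{ii'}=\frac12\sum_k(\alpha^k_i\beta^k_{i'}+\alpha^k_{i'}\beta^k_i)$. The last identity gives $\sum_{i'}\eta_{ii'}a_{i'}=-\eta a_i/2n$. Thus $\mathcal M^2=-\frac{\eta}{2n}\mathcal M$ and $\operatorname{tr}\mathcal M=\eta$, and therefore
\[
\det(1+z\mathcal M)=\Big(1-\frac{z\eta}{2n}\Big)^{-2n}.
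\]
The left side has degree at most $\dim W_1$ in $z$, while $\eta^N\neq0$. So $\dim W_1\geq N\geq5$, and the components have type $A$ or $D$ by Proposition \ref{prop:roots}.

Let $p$ run over the weights of the standard representation of the component $W_1$. The sum of the $p^{\otimes4}$ over all components is $G$-invariant. Apply \eqref{eq:cov} to it, with $s=p$ in type $D$ and $s=p-p'$ in type $A$. We find a constant $\lambda'$ such that the classes
\begin{equation}\label{eq:weights}
(\eta_p-\lambda'h)\,a_p,\qquad\text{and}\qquad a_pb_pc_p\ \text{ for holomorphic }a,b,c,
\end{equation}
do not depend on $p$.

At a general point of $Y$, the linear maps $e_p^*$ on holomorphic $1$-forms thus have the same third exterior power. If it were nonzero, they would have the same kernel and the same image, which would be the whole cotangent space. As $N\geq4$, they would then differ by cube roots of unity. Two of them would coincide, and some $e_{p-p'}$ would be constant. This is impossible, so $\dim e_p(Y)\leq2$ and $\eta_p^2a_p=0$ for all $p$.

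Suppose that $\eta_p^2\neq0$. Since $d\geq3$, we can choose $p'$ with $\eta_p^2\eta_{p'}\neq0$. Multiplying \eqref{eq:weights} by $\eta_p^2$ gives $\eta_p^2\eta_{p'}^2=\lambda'h\eta_p^2\eta_{p'}$. Hence $0=\eta_p^2\eta_{p'}^3=\lambda'^2h^2\eta_p^2\eta_{p'}$, and $\lambda'=0$ because $N\geq5$. But then $\eta_{p'}\eta_pa_p=\eta_{p'}^2a_{p'}=0$ for all $a$, so $\eta_p^2\eta_{p'}=0$. This contradiction shows that $e_p(Y)$ is a curve.
\end{proof}

Denote by $x^\perp$ and $\ell^\perp$ the subspaces of $B^\vee$ dual to a point $x$ and a line $\ell$.

\begin{prop}\label{prop:surface}
There are a nondegenerate surface $Z\subset B^\vee$ and a rational local system $\cL$ of rank one on an open subset of $Z$, with the following properties. Let $C$ be the normalization of a general section $Z\cap x^\perp$ and let $I=IH^1(Z,\cL)$. Put $\epsilon=1$ if $\cL$ is trivial and $\epsilon=0$ otherwise. Then
\begin{equation}\label{eq:radon}
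H^1(C,j_*\cL)=V_x\oplus I,\qquad IH^2(Z,\cL)=T\oplus\Q^\epsilon,\qquad\bigoplus_{z\in Z\cap\ell^\perp}\cL_z=W\oplus\Q^\epsilon,
\end{equation}
and $I$ is a Hodge substructure of $H^3(X,\Q)$. If $Z$ is a cone, then $\dim I\leq2$.
\end{prop}

\begin{proof}
The curves $C_x=e_s(Y)$ of Proposition \ref{prop:curve} sweep out a variety $\mathcal C\subset A$ of dimension $n+1$. For a general $c\in C_x$, the tangent line of $C_x$ at $c$ lies in $\mathrm{Lie}(A_x)=T_x^*B$. It defines a hyperplane $y(c)\subset B$ through $x$.

By Theorem \ref{thm:FWZ}(4), over a general line through $x$ in $y(c)$ exactly one of our sections passes through $c$. By Theorem \ref{thm:FWZ}(3) these sections are tangent to the kernel of the symplectic form restricted to $\mathcal C$, and this restriction is nonzero. So the kernel has rank $n-1$, and the sections sweep out the leaf through $c$, which projects birationally onto $y(c)$. The space of leaves is thus an algebraic surface $S'$ with a rational map $y$ to $B^\vee$, and $C_x$ is birational to $y^{-1}(x^\perp)$. As $A_x$ is simple, the tangent directions of $C_x$ span $x^\perp$. So the image $Z$ of $y$ is a nondegenerate surface.

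Since $V_x$ embeds in $H^1$ of the normalization of $C_x$, it occurs in $H^1(C,j_*\cL)$ for some irreducible summand $\cL$ of $y_*\Q$. The Radon transform of $IC(Z,\cL)$ is the sum of one simple perverse sheaf and of constant sheaves \cite{Bry}. The simple one must be $IC(V)$, which is the first formula of \eqref{eq:radon}. The projective bundle formula for the universal hyperplane section gives the second formula, and also $I\cong IH^2(B,V)$. The latter is a summand of $H^3(X,\Q)$ by the decomposition theorem. The third formula comes from blowing up $Z\cap\ell^\perp$.

It remains to show that $\rho=\operatorname{rank}\cL$ equals one. A general plane $\Pi\subset B$ defines a projection $Z\to\Pi^\vee$ with fibers $Z\cap\ell^\perp$. A branch curve of $W$ in $\Pi^\vee$ is either a line or the dual of a nonlinear component of $\Delta\cap\Pi$. In the second case the local monodromy is a half twist.

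Assume that $Z$ is not a cone. Then the normalization of $Z$ ramifies with index two over some curve of $\Pi^\vee$ which is not a line. Indeed, we may take the image of the edge of regression if $Z$ is a tangent developable, and of the polar curve otherwise. The half twist there exchanges two summands $\cL_z$. It has even order, so it is a reflection, and $\rho=1$.

Assume now that $Z$ is a cone, of degree $d\geq n-1$. The local system $\cL$ has no invariants on a general ruling $f$, since otherwise it would come from the base and $V$ would be constant. Put $e=\dim H^1(f,j_*\cL)$, an even number. The Leray spectral sequence gives $\dim I\leq e$, and $e>0$ because $T\subset IH^2(Z,\cL)$. Along $f$, the codimensions of the local invariants away from the vertex add up to at least $e+\rho$. So $2n+e\geq\dim H^1(C,j_*\cL)\geq d(e+\rho)-2\rho$, which gives
\[
2n\geq(n-2)e+(n-3)\rho .
\]
For $n\geq6$ this forces $\rho=1$ and $e=2$.
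\end{proof}

Put $q=\frac12\dim I$. The Lie algebra $\mathfrak{so}(T)$ of the Hodge group acts on $H^3(X)$ and induces its Hodge structure, whose only types are $(2,1)$ and $(1,2)$ \cite{LL}. So every Hodge substructure of $H^3(X)$ is a self-dual sum of spin or half-spin representations. From their dimensions we read off that, if $q>0$,
\begin{equation}\label{eq:spin}
\begin{gathered}
q\geq t-4,\text{ and every simple factor of $I$ has dimension at least }4,\\
\text{with equality only if }t=5 .
\end{gathered}
\end{equation}
For $t=6$ we use here that the two half-spin representations are dual to each other.

\section{The surface is abelian}

Let $\overline S$ be the normalization of $Z$ if $\cL$ is trivial, and the normal double cover defined by $\cL$ otherwise. We call these the cases of \emph{degree one} and \emph{degree two}. Let $S$ be the minimal resolution of $\overline S$, with map $\varphi:S\to Z$, and let $D$ be the preimage of a general hyperplane section. A curve in $S$ is \emph{exceptional} if $\varphi$ contracts it. In degree two, $\iota$ is the covering involution and a superscript $-$ denotes anti-invariant parts. In degree one the superscript is to be ignored.

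By \eqref{eq:radon}, $H^0(K_S)^-$ is spanned by one form $\sigma_S$, and $h^0(K_D)^-=n+q$. The residue sequence gives $h^0(K_S+D)^-=n+1$, that is,
\begin{equation}\label{eq:adjoint}
H^0(K_S+D)^-=\sigma_S\cdot H^0(B^\vee,\O(1)).
\end{equation}
Moreover $\deg Z=m+\epsilon$. In degree two, let $2c$ be the number of branch points of $D\to C$, so that $n+q=g(C)-1+c$. Adjunction and Lemma \ref{lem:lattice} give
\begin{equation}\label{eq:KD}
K_S\cdot D=\begin{cases}2q+t-9&\text{in degree one,}\\ 2(2q+t-6-c)&\text{in degree two.}\end{cases}
\end{equation}
If $K_S\cdot D=0$ then $K_S=0$. Indeed, $\operatorname{div}\sigma_S$ is then exceptional, and $K_S$ is nonnegative on exceptional curves.

\begin{lem}\label{lem:irregular}
In degree two, $q=0$.
\end{lem}

\begin{proof}
Suppose that $q>0$, so $q\geq2$ by \eqref{eq:spin}. An antisymplectic involution of a K3 or abelian surface has $q\leq1$. Hence $K=\operatorname{div}\sigma_S$ has a non-exceptional component. Let $a$ be the map from $S$ to the anti-invariant part of its Albanese variety.

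\emph{Step 1: $Z$ contains only finitely many lines.} By Proposition \ref{prop:surface} it is not a cone. Suppose that it is ruled by lines, and let $f\subset S$ be the preimage of a general ruling. As for cones, $f$ is connected of genus at least $q$, so $K\cdot f>0$. The divisor $D-f$ is nef and big, hence $H^0(K_S+D)^-$ surjects onto $H^0(K_f+D|_f)^-$. The latter has no base points, which contradicts \eqref{eq:adjoint}.

\emph{Step 2: the components of $K$.} Let $x$ be a general point of a non-exceptional component $\Gamma$ of $K$. By \eqref{eq:adjoint}, the system $|K_S+D|$ does not separate $x$ from $\iota x$, and $x$ is a base point if $x=\iota x$. We have $D^2\geq18$, so Reider's theorem \cite{Rei} applies. A curve of $D$-degree one maps isomorphically onto a line, so it cannot contain two points of a fiber of $\varphi$. Hence there is an effective divisor $E$ through $x$ and $\iota x$ with $E^2=0$, and with $D\cdot E=2$ if $x\neq\iota x$ and $D\cdot E=1$ otherwise.

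The non-exceptional components of $E$ map onto lines. By Step 1 they form exactly the reduced curve $\Gamma\cup\iota\Gamma$. Let $P_\Gamma$ be the numerical pullback to $S$ of its image in $\overline S$. Then $P_\Gamma^2\geq E^2=0$, so $P_\Gamma$ is nef, and $D\cdot P_\Gamma\leq2$. Modulo exceptional curves, $K$ is a positive combination of such classes. For nef classes the Hodge index theorem gives
\begin{equation}\label{eq:hodge}
(N_1\cdot N_2)\,D^2\leq2(N_1\cdot D)(N_2\cdot D).
\end{equation}

\emph{Step 3: a bound for the genus.} Let $\Theta$ be the union of an exceptional curve and its conjugate, and put $k=1$; or let $\Theta=\Gamma\cup\iota\Gamma$, and put $k=2$. We claim that the normalization of $\Theta$ has at most $k$ independent anti-invariant holomorphic $1$-forms.

Blow up $S$ equivariantly so that the moving part $M$ of the system of hyperplanes through $\varphi(\Theta)$ is free. We view sections of adjoint bundles as rational $2$-forms. Then $h^0(K_S+M)^-\geq n+1-k$, while $h^0(K_S+M+\Theta)^-\leq n+1$ by \eqref{eq:adjoint}. So it suffices to show that the coboundary $H^0(\omega_\Theta(M))\to H^1(K_S+M)$ vanishes.

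If $M$ is big, the target is zero. This is so for $k=1$, as $Z$ is not a cone. Otherwise $M$ is the pullback of a divisor of degree at least $n-2$ on a curve. Since $M\cdot\Theta\leq D\cdot P_\Gamma\leq2$, the curve $\Theta$ is vertical, and Kollár's injectivity theorem \cite{Kol} applies. This proves the claim. By \eqref{eq:spin}, the map $a$ contracts every exceptional curve.

\emph{Step 4: $a$ contracts every component of $K$.} Suppose that it does not contract $\Gamma$. By Step 3 and \eqref{eq:spin}, $a(\Gamma)$ generates an abelian surface and $t=5$. Thus $D^2=4n+2\geq26$. The Hodge index theorem gives $\Gamma^2\leq0$, so
\[
K\cdot P_\Gamma\geq K\cdot\Gamma\geq2-\Gamma^2\geq2 .
\]
Hence $P_\Gamma+P_{\Gamma'}$ is nef and big for some component $\Gamma'$, and its support generates the target of $a$. In particular $q\leq4$. By \eqref{eq:KD} and \eqref{eq:hodge},
\[
K\cdot P_\Gamma\leq\frac{4(2q-1)}{13}<3 .
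\]
So every component not contracted by $a$ has square zero. By \eqref{eq:hodge} any two of them have intersection number zero. They are then numerically proportional and generate the same abelian surface. Thus $q=2$ and $K\cdot P_\Gamma\leq12/13$, a contradiction.

\emph{Step 5.} Now $a$ contracts the support of the nonzero nef class $P_\Gamma$, so $a(S)$ is a curve. As $K$ is vertical, $S$ is an elliptic surface over a curve of genus at least $q$. The involution acts nontrivially on this curve. So $\varphi$ is birational on a general fiber, which therefore has $D$-degree at least $3$.

We have $\chi(\O_S)\geq1$. Otherwise $S$ would be dominated by the product of a curve and an elliptic curve $E_0$, and $T\otimes H^1(E_0)$ would have a quotient of level one. This is impossible, because $T$ has Hodge group $\mathrm{SO}(T)$ and $t\geq5$. The canonical bundle formula and \eqref{eq:KD} now give $2(2q+t-6)\geq3(2q-1)$. So $q<t-4$, contrary to \eqref{eq:spin}.
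\end{proof}

\begin{lem}\label{lem:K3}
If $q=0$, then $S$ is a K3 surface.
\end{lem}

\begin{proof}
By \eqref{eq:adjoint}, the zeros of $\sigma_S|_D$ are base points of $H^0(K_D)^-$. In degree one there are none, so $K_S=0$ and $S$ is a K3 surface.

In degree two, $H^0(K_D)^-=H^0(K_C+\xi)$, where $\xi$ is the line bundle of degree $c$ defining the cover. A zero $p\in C$ of $\sigma_S$ satisfies $h^0(p-\xi)>0$. Thus $\xi=\O(p)$ or $\xi=\O(p-p')$, and in both cases $C$ is hyperelliptic. Also $\O_C(1)$ is special, since $K_C-\O_C(1)-(p-\xi)$ is effective. This is impossible, because $\O_C(1)$ maps $C$ birationally. So $K_S=0$. An abelian surface would have $q=1$, hence $S$ is a K3 surface.
\end{proof}

\begin{lem}\label{lem:notK3}
The surface $S$ is not a K3 surface.
\end{lem}

\begin{proof}
Suppose that it is. We will show that $r\leq4$, contrary to Proposition \ref{prop:RR}. Let $R$ be the number of exceptional curves, and put $c=0$ in degree one.

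\emph{Step 1: $Z$ is not ruled by lines, $c\leq2$, $R\leq12$, and $R\leq7$ if $c>0$.} In degree one, \eqref{eq:KD} gives $t=9$, so $R=12$ by \eqref{eq:radon}.

In degree two we have $t=6+c$. If $|D|$ were hyperelliptic, $C$ would be rational, so $c=n+1$ and $t>n+3$. Hence, by \cite{SD}, the system $|D|$ embeds $\overline S$, and every nonzero effective divisor of nonnegative square has $D$-degree at least $3$. In particular $Z$ is not ruled by lines.

Every non-exceptional fixed curve of $\iota$ maps onto a line. Otherwise the half twist around its image in $\Pi^\vee$ would have even order, and would be the reflection changing the sign of one summand $\cL_z$. We have already found a reflection exchanging two summands. So $\Phi$ would contain two roots at angle $\pi/4$, which is absurd. The anti-invariant sections of $D$ vanish on the fixed curves, so these curves are embedded by $\varphi$. There are thus $2c$ non-exceptional fixed curves, all of them lines.

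All fixed curves are therefore rational. Let $f\geq2c$ be their number, and let $\rho'$ be the number of pairs of exceptional curves exchanged by $\iota$. The Lefschetz formula and \eqref{eq:radon} give $t=12-f-\rho'$. So $c+f+\rho'=6$, and $c\leq2$.

Each remaining exceptional curve contains two fixed points. We view it as an edge of a graph whose vertices are the fixed curves. A cycle in this graph gives a divisor of nonnegative square, so it passes through at least three lines. For $c\leq1$ the graph is a forest, which gives $R\leq12$ for $c=0$ and $R\leq7$ for $c=1$. For $c=2$ we have $f=4$ and $\rho'=0$, and the graph is simple, so $R\leq6$.

\emph{Step 2: a lattice in $V$.} Let $M$ be $H_1(D,\Z)$ with its intersection form in degree one. In degree two, let $M$ be $(1-\iota)H_1(D,\Z)$ with half the intersection form. This lattice is integral, with Pfaffian $1$ if $c\leq1$ and $2$ if $c=2$.

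The members of a general pencil in our linear system on $\overline S$ are irreducible. For their images in $Z$ this is the Kronecker--Castelnuovo theorem. If a member splits as $D_1+\iota D_1$, then $D_1\equiv D/2$ on $\overline S$ by \eqref{eq:radon}. So $D_1$ moves in dimension at most $D^2/8+1<n-1$, and a general pencil avoids such members.

The pencil has a section, given by a base point. Hence the monodromy coinvariants of $H_1(D,\Z)$ are $H_1(\overline S_{\rm reg},\Z)$. This group has order at most $4$ if $R\leq12$, and is trivial if $R\leq7$. Indeed, by \cite{Nik}, the quotient of a K3 surface by a symplectic abelian group has $8$ exceptional curves if the group has order two, $12$ if it is $\Z/3$ or $(\Z/2)^2$, and at least $14$ for the other nontrivial groups. A quotient of a torus has at least $16$. Therefore $M_0=\sum_i(\mu_i-1)M$ has index at most $4$ in $M$, and Pfaffian at most $4$.

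\emph{Step 3: comparison with $\Lambda$.} Around a general tangent hyperplane of $Z$, the monodromy on $M$ is $x\mapsto x+\langle x,\gamma\rangle\gamma$ for some $\gamma\in M$. By Lemma \ref{lem:fibers} it is also some $\tau_\delta$. We scale the identification $M_\Q=\Lambda_\Q$ so that $\gamma=\delta$. Then the form on $M$ is $\theta$.

Let $p\geq5$ be a prime. Radon inversion with $\mathbb F_p$-coefficients shows that $M/pM$ has only one nontrivial composition factor. It is self-dual, and has no trivial quotient by Step 2. So it is irreducible. Then $\Lambda/p\Lambda$ has no trivial composition factor either, and $p\nmid r$.

For $p=2,3$ we claim that $M_0\subset\Lambda\otimes\Z_{(p)}$. In type I, the number $\theta(\mu_ix,x)=\pm\theta(x,\delta)^2$ is an integer for $x\in M$, so $(\mu_i-1)M\subset\Z\delta$. In type II, $(\mu_i-1)M=\mathfrak a\Lambda_i$ for a fractional ideal $\mathfrak a$ of $\Z[\zeta_6]$ whose norm is an integer. As $p$ does not split in this ring, $\mathfrak a$ is integral at $p$. This proves the claim. It follows that $r$ divides the Pfaffian of $M_0$, so $r\leq4$.
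\end{proof}

\begin{prop}\label{prop:abelian}
The surface $S$ is abelian of Picard number one, $D^2=2n+2$ and $B=|D|$. The abelian scheme $A$ is the family of the kernels of $\mathrm{Jac}(C)\to S$, for $C\in|D|$ smooth.
\end{prop}

\begin{proof}
By the three lemmas, we are in degree one and $q>0$. As $p_g(S)=1$, we have $\chi(\O_S)=2-q\geq0$. So \eqref{eq:spin} gives $q=2$ and $t=5$. By \eqref{eq:KD} we get $K_S=0$. Hence $S$ is abelian, of Picard number one, and $D^2=m+1=2n+2$. Therefore $B=|D|$, and $D$ is very ample by \cite{Rei}.

The vanishing cycles are conjugate up to sign, and they generate the kernel $M$ of $H_1(C,\Z)\to H_1(S,\Z)$. This lattice has Pfaffian $n+1$. Scaling as in the previous proof, we get $M\subset\Lambda$, compatibly with the forms. Since $r=n+1$, the two lattices are equal.
\end{proof}

\section{The deformation type}

It remains to identify the torsor $\pi^{-1}(U)$ under $A$. We untwist it by a deformation, as Markman does for $K3^{[n]}$-type in \cite{Mar}.

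\begin{prop}\label{prop:final}
The manifold $X$ is of $\Kum_n$-type.
\end{prop}

\begin{proof}
Let $p:\mathcal D\to B$ be the universal curve; its total space is a projective bundle over $S$. Shrink $B^\circ$, keeping its complement of codimension at least two, so that the curves over it are integral with at most one node. Over $B^\circ$, the Néron model of $A$ is the kernel $\mathcal A$ of $\Pic^0_{\mathcal D/B}\to S$. The smooth locus $X^\circ$ of $\pi$ over $B^\circ$ has local sections, and is an $\mathcal A$-torsor \cite{KOS,KimNeron}. Its complement in $X$ has codimension at least two.

Put $\mathcal D^\circ=p^{-1}(B^\circ)$. By purity $\mathrm{Br}(\mathcal D^\circ)=\mathrm{Br}(S)$, so the Leray spectral sequence gives an exact sequence
\[
\mathrm{Br}(S)\to H^1(B^\circ,\Pic_{\mathcal D/B})\to H^3(B^\circ,\mathbb G_m)\to H^3(\mathcal D^\circ,\mathbb G_m).
\]
The last map is injective. Indeed, a class in $H^3(B^\circ,\mathbb G_m)=H^3(B^\circ,\Q/\Z)$ is determined by its residues at the codimension two points of $B$. The curves over these points are reduced, because the critical locus of $p$ is irreducible of dimension $n-1$ and dominates $\Delta$. So the residues survive on $\mathcal D$. Hence the class of $X^\circ$ in $H^1(B^\circ,\Pic_{\mathcal D/B})$ comes from $\mathrm{Br}(S)$.

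As $H^3(S,\Z)$ is torsion-free, this Brauer class is the exponential of an element
\[
\tau\in H^2(S,\O_S)=H^1(B,R^1p_*\O_{\mathcal D})=H^1(B,\Omega_B).
\]
Here $\Omega_B\subset R^1p_*\O_{\mathcal D}$ extends $\mathrm{Lie}(\mathcal A)$. Since $\Omega_B$ is simple, this identification agrees up to a scalar with the one given by $\sigma$. Reglue $X$ by the vertical flows of a cocycle representing $-\tau$. The result $X'$ is a degenerate twistor deformation of $X$ \cite{AR}, and it is Kähler \cite{SV}. Thus $X'$ is a HK manifold deformation equivalent to $X$. Its Picard number is at most two, because the Hodge structure $F^\perp/F\cong T$ is unchanged.

The class of $X'^\circ$ in the analytic group $H^1(B^\circ,\Pic_{\mathcal D/B})$ is zero. So $X'^\circ$ is the preimage in some $\Pic^k_{\mathcal D/B}$ of a holomorphic section of $S\times B^\circ\to B^\circ$. Such a section is constant. Therefore $X'^\circ$ is isomorphic to an open subset of the Albanese fiber $K_v$ of the moduli space of sheaves on $S$ with Mukai vector $v=(0,D,\chi)$. After tensoring by $D$ we may assume $\chi\neq0$. The isomorphism extends across codimension two to a bimeromorphic map $X'\dashrightarrow K_v$.

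Suppose that $v$ is not primitive. As $v^2=2n+2>8$, the symplectic variety $K_v$ is singular, with singular locus of codimension at least four \cite{KLS}. So it is terminal, and its class group is $\Pic(X')$, of rank at most two. It is projective and fibered over $B$, hence it is $\Q$-factorial. But a $\Q$-factorial terminal symplectic variety birational to a HK manifold is smooth \cite{Nam,GLR}. This is a contradiction.

So $v$ is primitive, and $K_v$ is of $\Kum_n$-type \cite{Yos}. Bimeromorphic HK manifolds are deformation equivalent \cite{Huy}. This proves the proposition, and with it Theorem \ref{thm:main}.
\end{proof}

\end{document}
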